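\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\MM}{\mathcal{M}(G)}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ghat}{\widehat{G}}
\newcommand{\Hhat}{\widehat{H}}
\newcommand{\gammahat}{\widehat{\gamma}}
\newcommand{\Om}{\varOmega}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

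\begin{document}

\title[Realization of absolutely continuous spectra]
{Realization of all absolutely continuous spectra\\ by measure dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the absolutely continuous spectra of probability preserving
actions of $\ZZ^a\times\RR^b$. A non-zero representation with absolutely
continuous spectrum occurs on the orthogonal complement of the constants if
and only if its multiplicity function is symmetric and its spectrum is the
whole dual group. Any non-zero finite symmetric diffraction measure
subordinate to it can be prescribed at the same time. In particular, every
non-empty subset of $\NN\cup\{\infty\}$ is the set of spectral multiplicities
of a mixing transformation, Lebesgue spectrum occurs with every finite
multiplicity, and absolutely continuous spectrum need not be Lebesgue.
\end{abstract}

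\maketitle

\section{Introduction}
The subject of this article is the inverse problem for the spectra of
dynamical systems, in the form in which it arises in diffraction theory.

A solid, ordered or not, is modelled by a translation invariant probability
measure on a space of measures. Such a model has two spectra. The diffraction
measure records what a scattering experiment sees. The dynamical spectrum is
that of the translation representation on the $L^2$-space of the model. The
first is contained in the second \cite{Dwo}, and the inclusion can be strict
\cite{EM,BLE}. One would like to know which spectra occur, and how far one of
the two restricts the other.

For pure point spectrum there is a full answer. Following
\cite{LMS,BL,Gou}, Lenz and Strungaru \cite{LS} showed for very general
measure dynamical systems that the diffraction is pure point exactly when the
dynamical spectrum is, and that the Bragg peaks then generate the group of
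eigenvalues. Conversely, every countable subgroup of the dual group is the
spectrum of an ergodic system \cite{HvN}. For the corresponding inverse
problem of diffraction see \cite{LM}.

At the other extreme lies diffuse scattering, that is, absolutely continuous
spectrum. Here the standard examples, such as Bernoulli shifts, Gaussian
systems and horocycle flows, all have Lebesgue spectrum of infinite
multiplicity. Three classical questions ask what else can happen, see
\cite{KT,KL,Dan13}. Can Lebesgue spectrum have a given finite multiplicity?
Can the spectrum be absolutely continuous without being Lebesgue? And which
sets of integers are sets of spectral multiplicities of an ergodic
transformation, of any spectral type?

Lebesgue components of finite even multiplicity, accompanied by point
spectrum, were found in \cite{MN,Ag89,Lem}. Banach's problem, which is the
first question for multiplicity one, was solved by a smooth example in the
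recent preprint \cite{OAI}. This is the closest earlier result known to us.
The known answers to the third question include all sets containing $1$
\cite{KwL}, all sets containing $2$ \cite{KaL,Dan10} and all singletons
\cite{Ag05}. Further families are surveyed in \cite{Dan13}. We know of no
earlier general answer to any of the three questions.

Our aim is to settle the absolutely continuous case completely for the groups
$G=\ZZ^a\times\RR^b$. Such a spectrum is described by a multiplicity function
$n:\Ghat\to\{0,1,\ldots,\infty\}$. We prove that

\begin{itemize}
\item a non-zero $n$ belongs to a dynamical system if and only if
$n(-\lambda)=n(\lambda)$ and the set $\{n>0\}$ has positive measure in every
non-empty open set (Theorem~\ref{main});

\item the system can then be chosen to have any given non-zero, finite,
symmetric, absolutely continuous diffraction measure which is carried by
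$\{n>0\}$ (Theorem~\ref{maindiff}).
\end{itemize}

The first two questions therefore have positive answers, and the answer to the
third is that all non-empty sets occur. The contrast with \cite{LS} is
complete. Bragg peaks generate a group, whereas diffuse scattering forces
nothing on the dynamical spectrum beyond symmetry and full support. The main
new tool is

\begin{itemize}
\item a separation theorem, which moves the distributions of finitely many
linear forms onto disjoint subsets of a prescribed set, while almost preserving
a given matrix valued combination of them (Theorem~\ref{separation}).
\end{itemize}

Some of the ingredients are familiar. Category arguments in ergodic theory go
back to Halmos \cite{Hal}. Lemma~\ref{holes} rests on the continuity of
convolutions, as does the theorem of Steinhaus on difference sets.
Lemma~\ref{colouring} is a version of the second moment count of linear
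patterns in random sets, under the hypothesis called finite complexity in
\cite{GT}. The proof is logically independent of \cite{OAI}, from which we
quote only the main statement, and it does not give smooth systems. It does
not cover singular spectra, where further obstructions exist \cite{FS}.

\medskip

Section~\ref{Spectrum} contains the necessary conditions and a reduction to
simple spectrum for a larger group. The separation theorem is proved in
Section~\ref{Forms}, which involves no dynamics. In Section~\ref{Space} we
introduce the Polish space of all systems which contain a given
representation. In Section~\ref{Models} we approximate such systems by random
torus rotations, and conclude that a generic one contains nothing else apart
from the constants. The main results follow in Section~\ref{Dynamical}.
Section~\ref{Consequences} gives the consequences for multiplicities and for
Delone sets.

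\section{Absolutely continuous spectrum and measurable dynamical systems}
\label{Spectrum}

This section fixes the notation and identifies the candidates for the
spectrum. It then shows how to encode a multiplicity function by a set.

\medskip

Throughout, $G=\ZZ^a\times\RR^b$ with $d:=a+b\geq1$, so that
$\Ghat=\TT^a\times\RR^b$ with $\TT=\RR/\ZZ$. We write $e(x)=e^{2\pi ix}$,
$(\lambda,g)$ for the value of a character, and $|E|$ for Haar measure. Subsets
of dual groups are Borel sets, and null sets are ignored.

A \emph{dynamical system} is a measure preserving Borel action $T$ on a
standard probability space $(\Om,P)$. It induces the unitary representation
$U^gf=f\circ T^g$. The orthogonal complement of the constants is denoted by
$L^2_0(\Om)$. For measurable $n:\Ghat\to\{0,1,\ldots,\infty\}$ set
\[
  \cH_n:=\bigoplus_{i\geq1}L^2(\{n\geq i\}),
\]
and let $g$ act by multiplication with $\lambda\mapsto(\lambda,g)$. By the
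spectral theorem, each separable representation with absolutely continuous
spectrum is equivalent to $\cH_n$ for a unique $n$. If $L^2_0(\Om)$ is
equivalent to $\cH_n$, we say that the system has \emph{absolutely continuous
spectrum with multiplicity function $n$}. Such a system is mixing, by the
Riemann--Lebesgue lemma.

\begin{definition}
A set is called \emph{thick} if it meets every non-empty open set in positive
measure. The function $n$ is called \emph{admissible} if
$n(-\lambda)=n(\lambda)$ almost everywhere and $\{n>0\}$ is thick.
\end{definition}

The next lemma is classical. We recall the argument.

\begin{lemma}\label{necessary}
If a dynamical system has absolutely continuous spectrum with multiplicity
function $n\neq0$, then $n$ is admissible.
\end{lemma}
\begin{proof}
Complex conjugation commutes with $U$ and reflects the spectrum, so $n$ is
symmetric. Let $S$ be the closed support of the spectral measure of $U$ on
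$L^2(\Om)$. Take $\lambda_1,\lambda_2\in S$ and a compact neighbourhood $O$ of
$0$. Applying operators $\int\varphi(g)U^g\dd g$ with suitable
$\varphi\in L^1(G)$ to bounded functions, we obtain bounded $f_i\neq0$ with
spectrum in $\lambda_i+O$. By ergodicity, $f_1\cdot U^gf_2\neq0$ for some $g$.
This product has spectrum in $\lambda_1+\lambda_2+O+O$. Hence $S$ is a closed
subgroup. It has positive measure and $\Ghat$ is connected, so $S=\Ghat$. This
says that $\{n>0\}$ is thick.
\end{proof}

We will construct actions of the larger group
\[
  H:=\RR^d\times\TT,\qquad \Hhat=\RR^d\times\ZZ ,
\]
which contains $G$ as a subgroup of $\RR^d\times\{0\}$. The sets
$\RR^d\times\{\kappa\}$ are called the \emph{sheets} of $\Hhat$. Restriction of
characters is a covering map $\pr:\Hhat\to\Ghat$ which locally preserves Haar
measure and has a countably infinite kernel. For $E\subset\Hhat$, the group $H$
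acts on $L^2(E)$ by multiplication. The restriction of this representation to
$G$ is $\cH_n$ with
\begin{equation}\label{count}
  n(\lambda)=\#\bigl(E\cap\pr^{-1}(\lambda)\bigr).
\end{equation}

\begin{lemma}\label{lift}
Let $n$ be admissible and let $D\subset\{n>0\}$ be symmetric and of positive
measure. Then there are symmetric sets $\varSigma\subset E\subset\Hhat$ such
that $E$ is thick, \eqref{count} holds, $\pr$ maps $\varSigma$ bijectively onto
$D$, and $\varSigma\cap(\RR^d\times\{1\})$ has positive measure.
\end{lemma}
\begin{proof}
Let $\Ghat_+$ be the set where the first coordinate lies in $(0,\frac12)$ if
$a>0$, and in $(0,\infty)$ otherwise. Let $O_1,O_2,\ldots$ be a base of the
topology of $\pr^{-1}(\Ghat_+)$ consisting of balls on which $\pr$ is
injective. Number them so that $O_1\subset\RR^d\times\{1\}$ and
$|\pr(O_1)\cap D|>0$.

Choose inductively disjoint, compact, nowhere dense sets
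$C_i\subset\pr(O_i)\cap\{n>0\}$ of positive measure, with $C_1\subset D$. This
is possible because $\pr(O_i)\setminus(C_1\cup\dots\cup C_{i-1})$ is open and
non-empty. Let $s$ be a Borel section of $\pr$ over $\Ghat_+$ with
$s(C_i)\subset O_i$ for all $i$, and enumerate the kernel of $\pr$ as
$0=\gamma_0,\gamma_1,\ldots$. The sets
\[
  E:=\pm\{s(\lambda)+\gamma_r:\lambda\in\Ghat_+,\ 0\leq r<n(\lambda)\},
  \qquad \varSigma:=\pm\, s(D\cap\Ghat_+)
\]
have the required properties, since every non-empty open set contains some
$O_i$ or $-O_i$.
\end{proof}

\section{Linear forms with separated distributions}\label{Forms}

We now prove the abstract result on which the construction rests. It combines
two ways of reweighting a density.

\medskip

Fix $N\in\NN$. For $\alpha=(\alpha_0,\ldots,\alpha_{N-1})\in(\RR^d)^N$ and
$\nu\in\ZZ^N$ put
\[
  \nu\cdot\alpha:=\sum_r\nu_r\alpha_r\in\RR^d,\qquad
  \lambda_\nu(\alpha):=(\nu\cdot\alpha,\nu_0)\in\Hhat .
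\]
Let $A=-A$ be a non-empty finite set of primitive vectors of $\ZZ^N$, and let
$A_+$ contain one element of each pair $\pm\nu$. Any two distinct elements of
$A_+$ are linearly independent. For an integrable function $\rho\geq0$ on
$(\RR^d)^N$, we denote by $\rho_\nu$ the density of the image of
$\rho\dd\alpha$ under $\lambda_\nu$. This function lives on one sheet, and
$\rho_{-\nu}(-\lambda)=\rho_\nu(\lambda)$.

The first lemma moves all the forms into a thick set.

\begin{lemma}\label{holes}
Let $E\subset\Hhat$ be symmetric and thick, let $\rho$ be a continuous
probability density with compact support, and let $\varepsilon>0$. Then there
is a probability density $\rho'$ such that, for all $\nu\in A$, the function
$\rho'_\nu$ vanishes outside $E$ and
\[
  \|\rho'_\nu-\rho_\nu\|_1\leq2\int_{\Hhat\setminus E}\rho_\nu+\varepsilon .
\]
\end{lemma}
\begin{proof}
We treat the elements of $A_+$ one after the other. Let $\nu$ be the next one,
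and let
\[
  \tau=\rho\prod_{\mu\in A'}w_\mu\circ\lambda_\mu
\]
be the function obtained so far. Here $A'\subset A_+\setminus\{\nu\}$, and the
$w_\mu\geq0$ are bounded and measurable. Identify the sheet of $\nu$ with
$\RR^d$. Disintegrate Lebesgue measure as $\dd\beta\dd s$ along the parallel
affine spaces $V_s=\{\alpha:\nu\cdot\alpha=s\}$. We claim that
\begin{equation}\label{modulus}
  \omega(v):=\sup_s\int_{V_s}|\tau(\alpha+v)-\tau(\alpha)|\dd\beta(\alpha)
  \longrightarrow0\qquad(v\to0).
\end{equation}
To see this, translate one factor of $\tau$ at a time. The factor $\rho$ is
uniformly continuous and confines $\alpha$ to a compact set. For $\mu\in A'$,
the vectors $\mu$ and $\nu$ are independent, so $\lambda_\mu$ maps $V_s$ onto a
sheet, with a linear part which does not depend on $s$. Translating $w_\mu$
therefore costs at most a constant times the $L^1$-distance, on a fixed compact
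set, between $w_\mu$ and its translate by $\mu\cdot v$. This proves
\eqref{modulus}. In particular, $\tau_\nu$ is continuous.

Divide the sheet into cubes $Q$ of side $\delta$. On the finitely many cubes
which meet $K:=\lambda_\nu(\supp\rho)$ put $w:=|Q|\,|E\cap Q|^{-1}1_E$, and put
$w:=0$ elsewhere. As $E$ is thick, $w$ is well defined and bounded. On each
cube which meets $K$,
\begin{equation}\label{cube}
  \int_Q(w-1)=0,\qquad\int_Q|w-1|=2|Q\setminus E|\leq2|Q| .
\end{equation}
Set $\tau':=\tau\cdot w\circ\lambda_\nu$, so that $\tau'_\nu=w\tau_\nu$. By
\eqref{cube} and the continuity of $\tau_\nu$, as $\delta\to0$,
\[
  \int\tau'\longrightarrow\int\tau,\qquad
  \|\tau'_\nu-\tau_\nu\|_1\longrightarrow2\int_{\Hhat\setminus E}\tau_\nu .
\]

Next, let $\mu\in A_+\setminus\{\nu\}$. For measurable $u$ with $|u|\leq1$ we
have
\[
  \int u\,(\tau'_\mu-\tau_\mu)=\int_K(w-1)\varPhi_u,\qquad
  \varPhi_u(s):=\int_{V_s}u(\lambda_\mu(\alpha))\,\tau(\alpha)\dd\beta(\alpha).
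\]
By independence there is a linear map $s\mapsto v(s)$ with $\nu\cdot v(s)=s$
and $\mu\cdot v(s)=0$. Translation by $v(s')$ leaves $u\circ\lambda_\mu$
unchanged, so $|\varPhi_u(s+s')-\varPhi_u(s)|\leq\omega(v(s'))$. The functions
$\varPhi_u$ are thus equicontinuous, and they vanish outside $K$. By
\eqref{cube}, the integral tends to $0$ uniformly in $u$. Hence
$\|\tau'_\mu-\tau_\mu\|_1\to0$.

So the step for $\nu$ changes the total mass and the distributions of the other
forms by as little as we please. After the last step we normalize. The
resulting density vanishes unless all $\lambda_\nu(\alpha)$ lie in $E$.
\end{proof}

The second lemma makes the distributions mutually singular. The symbol $\EE$
refers to an auxiliary random choice.

\begin{lemma}\label{colouring}
Let $\rho$ be a probability density and let $c>0$. Let
$q_\nu:\Hhat\to[c,1]$, $\nu\in A$, be measurable, with $\sum_\nu q_\nu=1$ and
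$q_{-\nu}(-\lambda)=q_\nu(\lambda)$. For $\delta>0$ there are a random
partition $(S_\nu)_{\nu\in A}$ of $\Hhat$ with $S_{-\nu}=-S_\nu$ and
$\EE1_{S_\nu}=q_\nu$, and a random bounded non-negative multiple $\rho'$ of
$\rho$, such that $\rho'_\nu$ vanishes outside $S_\nu$ and, as $\delta\to0$,
\[
  \EE\,\bigl\|\rho'_\nu-1_{S_\nu}\rho_\nu/q_\nu\bigr\|_1\longrightarrow0,
  \qquad \EE\,\Bigl|\int\rho'-1\Bigr|\longrightarrow0 .
\]
\end{lemma}
\begin{proof}
Divide the half of $\Hhat$ with positive first coordinate into cubes $Q$ of
side $\delta$. Attach to them independent variables $t_Q$, uniformly
distributed in $[0,1)$. For $\lambda\in Q$, cut $[0,1)$ into consecutive
intervals $I_\nu(\lambda)$ of lengths $q_\nu(\lambda)$. If
$t_Q\in I_\nu(\lambda)$, put $\lambda$ into $S_\nu$ and $-\lambda$ into
$S_{-\nu}$. Set
\[
  w_\nu:=1_{S_\nu}/q_\nu,\qquad
  \rho':=\rho\prod_{\mu\in A_+}w_\mu\circ\lambda_\mu .
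\]
Then $w_\nu\leq1/c$ and $\EE w_\nu(\lambda)=1$. Moreover, $w_\nu(\lambda)$
depends only on the variable of the cube which contains $\lambda$ or
$-\lambda$.

Fix $\nu\in A_+$ and let
$R:=\prod_{\mu\in A_+\setminus\{\nu\}}w_\mu\circ\lambda_\mu$. Then
$\rho'_\nu=w_\nu\rho_\nu M$, where $M(\lambda)$ is the conditional mean of $R$
under $\rho$, given $\lambda_\nu=\lambda$. It suffices to show
$\EE\int\rho_\nu(M-1)^2\to0$. Let $\alpha,\alpha'$ both have density $\rho$,
have the same value of $\lambda_\nu$, and be conditionally independent given
this value. Then $\int\rho_\nu(M-1)^2$ is the average over $(\alpha,\alpha')$
of
\begin{equation}\label{product}
  (R(\alpha)-1)(R(\alpha')-1).
\end{equation}

Almost surely, the points $\lambda_\mu(\alpha)$ and $\lambda_\mu(\alpha')$,
$\mu\in A_+\setminus\{\nu\}$, are pairwise distinct, even up to sign. Indeed,
$(\mu\pm\mu')\cdot\alpha\neq0$ almost surely for distinct $\mu,\mu'\in A_+$.
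Furthermore, the conditional law of $\lambda_\mu$ given $\lambda_\nu$ has a
density, because $\mu$ and $\nu$ are independent. For such $(\alpha,\alpha')$
and small $\delta$, all these points use different variables $t_Q$, so
\eqref{product} has expectation $0$. Since \eqref{product} is uniformly
bounded, dominated convergence gives the first assertion. The second follows in
the same way, with independent $\alpha,\alpha'$ and the product over all of
$A_+$.
\end{proof}

We write $|M|_1$ for the trace norm of a matrix and
$\|M\|:=\int_{\Hhat}|M(\lambda)|_1\dd\lambda$ for matrix valued functions. For
column vectors $x,y\in\CC^k$, a computation of the two eigenvalues gives
\begin{equation}\label{rankone}
  |xx^*-yy^*|_1=\bigl((|x|^2+|y|^2)^2-4|y^*x|^2\bigr)^{1/2}
  \geq\min_{|u|=1}|x-uy|^2 .
\end{equation}

Let $E\subset\Hhat$ be symmetric and thick, $J\subset E$ and
$h\in L^2(E,\CC^k)$, extended by zero. Let $B\subset A$, and let vectors
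$c_\nu\in\CC^k$ with $c_{-\nu}=\overline{c_\nu}$ be given for $\nu\in A$.
Define
\begin{equation}\label{defect}
  \varDelta(\rho):=\Bigl\|\sum_{\nu\in A}\rho_\nu\,c_\nu c_\nu^*-hh^*\Bigr\|
  +\sum_{\nu\in B}\int_{\Hhat\setminus J}\rho_\nu .
\end{equation}
The two lemmas combine into the following separation theorem.

\begin{theorem}\label{separation}
For every $\varepsilon>0$ there is $\delta>0$, depending only on $\varepsilon$
and $\|h\|_2$, with the following property. If $\varDelta(\rho)<\delta$ for a
continuous probability density $\rho$ with compact support, then there is a
probability density $\rho'$ with $\varDelta(\rho')<\varepsilon$ for which the
sets $\{\rho'_\nu>0\}$, $\nu\in A$, are pairwise disjoint subsets of $E$.
\end{theorem}

\textbf{Remark.} It is essential that $\delta$ does not depend on $N$ or $A$,
and that some of the $c_\nu$ may vanish.

\begin{proof}
Take $\delta<1$. As $h$ vanishes outside $E$ and $J\subset E$, we have
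\[
  \sum_{\nu\in A}|c_\nu|^2\int_{\Hhat\setminus E}\rho_\nu
  +\sum_{\nu\in B}\int_{\Hhat\setminus E}\rho_\nu\leq\varDelta(\rho).
\]
By Lemma~\ref{holes} we may therefore replace $\rho$ by a probability density,
again called $\rho$, such that $\varDelta(\rho)<3\delta$ and all $\rho_\nu$
vanish outside $E$.

At a point $\lambda$, put $M:=\sum_\nu\rho_\nu c_\nu c_\nu^*$, $\tau:=\tr M$
and $\zeta:=|M-hh^*|_1$. Let $q^0_\nu:=\rho_\nu|c_\nu|^2/\tau$ if $\tau>0$, and
$q_\nu^0:=1/\#A$ otherwise. We claim that
\begin{equation}\label{pointwise}
  \sum_{\nu\in A}\bigl|\rho_\nu c_\nu c_\nu^*-q^0_\nu hh^*\bigr|_1
  \leq\zeta+2\sqrt{\tau\zeta}.
\end{equation}
If $\tau=0$ or $h=0$, the left side equals $\zeta$. Otherwise let $y:=h/|h|$,
and let $x_\nu:=c_\nu/|c_\nu|$ whenever $c_\nu\neq0$. By \eqref{rankone} and
the Cauchy--Schwarz inequality, the left side is at most
\[
  \bigl|\tau-|h|^2\bigr|+2\tau\sum_\nu q_\nu^0\sqrt{1-|y^*x_\nu|^2}
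  \leq\zeta+2\sqrt{\tau\,\tr\bigl(M(1-yy^*)\bigr)} .
\]
Since $h^*(1-yy^*)h=0$, the last trace is at most $\zeta$. This proves
\eqref{pointwise}.

Apply Lemma~\ref{colouring} with $q_\nu:=(1-\delta)q^0_\nu+\delta/\#A$. As the
$S_\nu$ form a partition,
\[
  \EE\,\Bigl\|\sum_\nu1_{S_\nu}\frac{\rho_\nu}{q_\nu}c_\nu c_\nu^*-hh^*\Bigr\|
  =\int\sum_\nu\bigl|\rho_\nu c_\nu c_\nu^*-q_\nu hh^*\bigr|_1 .
\]
Also $\EE(1_{S_\nu}\rho_\nu/q_\nu)=\rho_\nu$,
$\sum_\nu|q_\nu-q_\nu^0|\leq2\delta$ and $\int\tau\leq\|h\|_2^2+3\delta$. For
sufficiently small cubes, \eqref{pointwise} thus gives
\[
  \EE\Bigl(\varDelta(\rho')+\Bigl|\int\rho'-1\Bigr|\Bigr)
  \leq4\delta+2\sqrt{3\delta(\|h\|_2^2+3\delta)}+2\delta\|h\|_2^2 .
\]
Choose an outcome which does not exceed this bound, and divide $\rho'$ by
$z:=\int\rho'$. Since
$\varDelta(\rho'/z)\leq(\varDelta(\rho')+|z-1|\,\|h\|_2^2)/z$, the assertion
follows for small $\delta$.
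\end{proof}

\section{The space of realizations}\label{Space}

Here we collect all systems which contain a given representation into one
Polish space.

\medskip

Let $E\subset\Hhat$ be symmetric. Call $f\in L^2(E)$ \emph{real} if
$f(-\lambda)=\overline{f(\lambda)}$. The real elements form a real Hilbert
space, invariant under $H$, whose complexification is $L^2(E)$. The action of
$H$ on $L^2(E)$ is also denoted by $U$.

\begin{definition}
A \emph{realization} of $L^2(E)$ is a dynamical system $(\Om,P,T)$ for the
group $H$, together with a linear isometry $W:L^2(E)\to L^2_0(\Om)$ which
intertwines the actions of $H$ and maps real elements to real functions.
\end{definition}

Realizations exist. One can take the Gaussian system of the representation,
with $W$ the embedding as the first chaos \cite{KT}. Our task is to find a
realization for which $W$ is onto.

Assume $|E|>0$ and fix an orthonormal basis $b_1,b_2,\ldots$ of real elements.
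The \emph{law} of a realization is the distribution of $(Wb_i)_i$ on
$\RR^\NN$. Let $\cP$ be the set of all laws, with the topology of weak
convergence.

\begin{lemma}\label{polish}
The space $\cP$ is Polish. Each of its elements is the law of a realization
whose $\sigma$-algebra is generated by the $Wb_i$. If $f_1,\ldots,f_r$ are real
and $\phi$ is continuous on $\RR^r$ with $|\phi(x)|\leq C(1+|x|^2)$, then
$\int\phi(Wf_1,\ldots,Wf_r)\dd P$ is a continuous function of the law.
\end{lemma}
\begin{proof}
Consider the probability measures $P$ on $\RR^\NN$ for which all coordinates
$x_i$ have mean zero and $\int(\sum a_ix_i)^2\dd P\leq\sum a_i^2$ for all
finite real sums. They form a tight and closed set, hence a compact metrizable
one. For such $P$, the map $b_i\mapsto x_i$ extends to a contraction $W_P$ with
values in $L^2(P)$. The functional $\chi_P(f):=\int\exp(iW_Pf)\dd P$ is
$1$-Lipschitz on real $f$. It is therefore continuous in $P$ for each fixed
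$f$. We impose two further conditions:
\begin{itemize}
\item[(a)] $\chi_P(U^gf)=\chi_P(f)$ for all $g\in H$ and all real $f$;
\item[(b)] $\int x_i^2\dd P=1$ for all $i$.
\end{itemize}
Condition (a) is closed. Condition (b) defines a $G_\delta$-set, because the
integrals are lower semicontinuous and at most $1$. Every law satisfies both.

Conversely, (b) makes the contraction $W_P$ an isometry. By (a), the sequence
$(W_PU^gb_i)_i$ has distribution $P$. So there are automorphisms of the measure
algebra of $P$ which send $W_Pf$ to $W_PU^gf$, and they form an action of $H$.
The induced representation is strongly continuous, as one checks on bounded
Lipschitz functions of finitely many coordinates. By Mackey's theorem
\cite{Mac}, such an action of a second countable locally compact group is
induced by a Borel action on a standard probability space. Thus $P\in\cP$. This
proves the first two statements.

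The distribution of $(Wf_1,\ldots,Wf_r)$ depends continuously on the law, since
its characteristic function does. Its second moments are constant on $\cP$.
Along a convergent sequence, the squares are therefore uniformly integrable,
which gives the last statement.
\end{proof}

\section{Approximation by random torus rotations}\label{Models}

In this section we show that a generic realization is onto. We fix a symmetric
thick set $E\subset\Hhat$ and a set $J\subset E\cap(\RR^d\times\{1\})$ of
positive measure. The set $J$ is needed only to prescribe the diffraction.

\medskip

The approximation step reads as follows. The map $\varPi$ in it is not claimed
to be equivariant.

\begin{prop}\label{approximation}
Let $(\Om,P,T,W)$ be a realization of $L^2(E)$. Let $h=(b_1,\ldots,b_k)$,
regarded as a column vector, and $X:=Wh$. Let $Y\in L^2_0(\Om)$ be real and
$\varepsilon>0$. Then there are a realization $(\Om',P',T',W')$ and a measure
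preserving map $\varPi:\Om'\to\Om$ such that
\begin{itemize}
\item[\rm(a)] $\|W'h-X\circ\varPi\|_2<\varepsilon$;
\item[\rm(b)] $\|W'f-Y\circ\varPi\|_2<\varepsilon$ for some real
$f\in L^2(E)$;
\item[\rm(c)] outside a set of probability less than $\varepsilon$, the map
$\varPi$ agrees with a Borel function of $W'f_1,\ldots,W'f_r$, for finitely
many real $f_i\in L^2(J\cup-J)$.
\end{itemize}
\end{prop}
\begin{proof}
Assume $\varepsilon<1$. Let $\delta$ be given by Theorem~\ref{separation} for
the tolerance $\varepsilon^2/4$, and put
$\varepsilon_0:=\min\{\delta,\varepsilon^2\}/4$. There are four steps.

\smallskip

\textit{Step 1: Transfer to a torus.} Choose a Borel map $\iota:\TT\to\Om$
which sends Lebesgue measure to $P$. Let $l\in\NN$ and $L>0$ be parameters. Cut
each factor of $\TT^l$ into two half circles. This divides $\TT^l$ into cells
indexed by $c\in\{0,1\}^l$. Let $c(y)$ be the index of the cell containing $y$,
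and $1_c$ the indicator function of cell $c$. Put $N:=1+d+l+2^l$ and write the
points of $\TT^N$ as
\[
  \theta=(s,x,y,u),\qquad s\in\TT,\quad x\in[0,1)^d,\quad y\in\TT^l,\quad
  u=(u_c)_{c\in\{0,1\}^l}.
\]
The coordinate $s$ has index $0$. The map
\[
  \varPi(\theta):=T^{(L x,\,s)}\,\iota\bigl(u_{c(y)}\bigr)
\]
sends Haar measure to $P$, because it does so for each fixed $(s,x,y)$.

For $Z\in L^2_0(\Om)$, let $\widehat Z(\kappa,j,i)$ be the Fourier coefficients
of the function $(s,x,v)\mapsto Z(T^{(Lx,s)}\iota(v))$ on
$\TT\times\TT^d\times\TT$. They vanish for $i=0$, since $Z$ has mean zero. Let
$\mathbf e_c$ be the unit vector belonging to $u_c$. The Fourier coefficient of
$Z\circ\varPi$ at
\begin{equation}\label{harmonics}
  \nu=(\kappa,j,p,i\,\mathbf e_c),\qquad
  \kappa\in\ZZ,\quad j\in\ZZ^d,\quad p\in\ZZ^l,\quad i\in\ZZ\setminus\{0\},
\end{equation}
equals $\widehat{1_c}(p)\widehat Z(\kappa,j,i)$, and all other coefficients
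vanish. Write $c_\nu\in\CC^k$ for the coefficients of $X\circ\varPi$.

The weights $b(p):=\sum_c|\widehat{1_c}(p)|^2$ form a product probability on
$\ZZ^l$. Each of its factors gives mass $4/\pi^2$ to $\{1,-1\}$. Hence the
vectors $p$ with no entry $\pm1$ have total weight $(1-4/\pi^2)^l$. Fix $l$ and
a finite symmetric set $\cQ$ of vectors $p$, each having an entry $\pm1$, such
that
\begin{equation}\label{tail}
  \bigl(1-b(\cQ)\bigr)\bigl(\|X\|_2^2+\|Y\|_2^2\bigr)<\varepsilon_0 .
\end{equation}
Let $A^\infty$ be the set of the vectors \eqref{harmonics} with $p\in\cQ$. All
of them are primitive. The left side of \eqref{tail} is the sum of the squared
coefficients of $X\circ\varPi$ and $Y\circ\varPi$ outside $A^\infty$, for every
value of $L$.

\smallskip

\textit{Step 2: Choice of the frequencies.} Let $\beta_1,\ldots,\beta_l$ be
independent random vectors in $\RR^d$ with a continuous, compactly supported
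density, and let $\eta>0$. Define a random $\alpha\in(\RR^d)^N$ as follows. Its
entry at $x_r$ is $L^{-1}$ times the $r$-th unit vector, its entry at $y_r$ is
$\eta\beta_r$, and its other entries are zero. For any
$\nu=(\kappa,j,p,\ast)\in\ZZ^N$ we then have
\[
  \lambda_\nu(\alpha)=\Bigl(j/L+\eta\sum_rp_r\beta_r,\ \kappa\Bigr).
\]
If $p\neq0$, this variable has a density $\rho^0_\nu$, equal to
$\psi_{p,\eta}(\,\cdot-j/L)$ on the sheet $\kappa$. Here
$\psi_{p,\eta}=\eta^{-d}\psi_p(\cdot/\eta)$, and $\psi_p$ is a bounded
probability density with compact support. With convolution taken in $\RR^d$ on
each sheet,
\begin{equation}\label{smoothed}
  \sum_{\nu\in A^\infty}\rho^0_\nu c_\nu c_\nu^*
  =\sum_{p\in\cQ}b(p)\,\psi_{p,\eta}*\varGamma_L,\qquad
  \varGamma_L:=\sum_{\kappa,j}\varGamma_{\kappa,j}\,\delta_{(j/L,\kappa)},
\end{equation}
where
$\varGamma_{\kappa,j}:=\sum_i\widehat X(\kappa,j,i)\widehat X(\kappa,j,i)^*$.

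By Parseval's identity in $v$, the matrix $\varGamma_{\kappa,j}$ is the
covariance of the random vector
$\iint e(-\kappa s-j\cdot x)\,U^{(Lx,s)}X\dd s\dd x$. As $W$ is an isometric
intertwiner,
\[
  \varGamma_{\kappa,j}=\int_{\RR^d}K(L\xi-j)\,(hh^*)(\xi,\kappa)\dd\xi,\qquad
  K(z):=\Bigl|\int_{[0,1)^d}e(z\cdot x)\dd x\Bigr|^2 .
\]
We have $\sum_jK(z-j)=1$. Also, the terms with $|z-j|>R$ have a sum which tends
to $0$ as $R\to\infty$, uniformly in $z$. Hence, for every
$\psi\in L^1(\RR^d)$, the quantity $\|\psi*\varGamma_L-\psi*(hh^*)\|$ is at
most
\[
  \sum_\kappa\int|h(\xi,\kappa)|^2\sum_jK(L\xi-j)\,
  \|\psi(\cdot-j/L)-\psi(\cdot-\xi)\|_1\dd\xi,
\]
and this tends to $0$ as $L\to\infty$. Furthermore,
$\|\psi_{p,\eta}*(hh^*)-hh^*\|\to0$ as $\eta\to0$. If we choose first $\eta$
small and then $L$ large, \eqref{tail} and \eqref{smoothed} give
\begin{equation}\label{close}
  \Bigl\|\sum_{\nu\in A^\infty}\rho^0_\nu c_\nu c_\nu^*-hh^*\Bigr\|
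  <2\varepsilon_0 .
\end{equation}

We impose one more requirement on $\eta$ and $L$. Let $(\xi^\circ,1)$ be a
density point of $J$, and let $j^\circ\in\ZZ^d$ be nearest to $L\xi^\circ$. Put
$\nu^\circ:=(1,j^\circ,(1,0,\ldots,0),0)$. Let $B$ consist of $\nu^\circ$ and
of its sums with the $N-1$ unit vectors of non-zero index. The set $B$
generates $\ZZ^N$, and its elements are primitive. Their components $p$ are
non-zero and lie in a fixed finite set. Their components $j$ satisfy
$j/L\to\xi^\circ$. For $\eta$ small and then $L$ large we therefore also have
\begin{equation}\label{inJ}
  \sum_{\nu\in B}\int_{\Hhat\setminus J}\rho_\nu^0<\varepsilon_0 .
\end{equation}

Now fix $\eta$ and $L$. Choose a finite symmetric $A^0\subset A^\infty$ outside
of which the squared coefficients of $X\circ\varPi$ and $Y\circ\varPi$ still
sum to less than $\varepsilon_0$. Let $X^\flat$ and $Y^\flat$ be the partial
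Fourier sums over $A^0$. They are real, and
\begin{equation}\label{flat}
  \|X^\flat-X\circ\varPi\|_2<\varepsilon/2,\qquad
  \|Y^\flat-Y\circ\varPi\|_2<\varepsilon/2 .
\end{equation}
Put $A:=A^0\cup B\cup-B$, and redefine $c_\nu:=0$ for $\nu\in A\setminus A^0$.
By \eqref{close} and \eqref{inJ}, the expression \eqref{defect} formed with the
$\rho^0_\nu$ is less than $4\varepsilon_0\leq\delta$.

Finally, add to $\alpha$ a small multiple of an independent random vector with
a continuous, compactly supported density on $(\RR^d)^N$. The sum has a
continuous, compactly supported density $\rho$. Each $\rho_\nu$, $\nu\in A$, is
the convolution of $\rho_\nu^0$ with an approximate identity. So
$\varDelta(\rho)<\delta$ if the multiple is small enough.

\smallskip

\textit{Step 3: The new realization.} Theorem~\ref{separation} provides a
probability density $\rho'$ with $\varDelta(\rho')<\varepsilon^2/4$ for which
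the sets $C_\nu:=\{\rho'_\nu>0\}$, $\nu\in A$, are disjoint subsets of $E$.
They satisfy $C_{-\nu}=-C_\nu$. Let $C_0$ be the rest of $E$, and let
$(\Om_0,P_0,T_0,W_0)$ be the Gaussian realization of $L^2(C_0)$. Put
\[
  \Om':=(\RR^d)^N\times\TT^N\times\Om_0,\qquad
  P':=\rho'(\alpha)\dd\alpha\otimes\dd\theta\otimes P_0 .
\]
An element $(t,s)\in H$ fixes $\alpha$, adds $\alpha_r\cdot t$ to $\theta_r$
for every $r$, adds in addition $s$ to $\theta_0$, and acts on $\Om_0$ by
$T_0$. Thus $g\in H$ multiplies a function $\varphi(\alpha)e(\nu\cdot\theta)$
by $(\lambda_\nu(\alpha),g)$. We regard $\varPi$, $X^\flat$ and $Y^\flat$ as
defined on $\Om'$. The map $\varPi$ is still measure preserving.

For $\lambda\in C_\nu$, let $\upsilon(\lambda)$ be the complex number of
modulus one with the argument of $h(\lambda)^*c_\nu$, and let
$\upsilon(\lambda):=1$ if this product vanishes. Then
$\upsilon(-\lambda)=\overline{\upsilon(\lambda)}$. Define
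\[
  W'f:=\sum_{\nu\in A}
  \Bigl(\frac{\upsilon f}{\sqrt{\rho'_\nu}}\Bigr)\bigl(\lambda_\nu(\alpha)\bigr)\,
  e(\nu\cdot\theta)+W_0(f1_{C_0}).
\]
The summands have mean zero and are mutually orthogonal. The one with index
$\nu$ has squared norm $\int_{C_\nu}|f|^2$. Since $C_0$ and the $C_\nu$
partition $E$, the map $W'$ is an isometry into $L^2_0(\Om')$. It intertwines
the actions and preserves reality. So we have obtained a realization.

\smallskip

\textit{Step 4: Verification.} The choice of $\upsilon$ attains the minimum in
\eqref{rankone}. As the $C_\nu$ are disjoint,
\[
  \|W'h-X^\flat\|_2^2
  =\sum_{\nu\in A}\int_{C_\nu}\bigl|\upsilon h-\sqrt{\rho'_\nu}\,c_\nu\bigr|^2
  +\int_{C_0}|h|^2\leq\varDelta(\rho')<\varepsilon^2/4 .
\]
Together with \eqref{flat} this gives (a). For $\nu\in A$ and $S\subset\Hhat$
we have
\begin{equation}\label{range}
  W'\bigl(\overline\upsilon\sqrt{\rho'_\nu}\,1_S\bigr)
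  =1_S(\lambda_\nu(\alpha))\,e(\nu\cdot\theta).
\end{equation}
With $S=\Hhat$ we see that $Y^\flat$ lies in the range of $W'$. Its preimage is
real, and (b) follows from \eqref{flat}. Now take $S=J$ and $\nu\in B$. The
functions \eqref{range} are then complex combinations of functions $W'f$ with
real $f\in L^2(J\cup-J)$. Outside a set of probability at most
$\varDelta(\rho')$, all $\lambda_\nu(\alpha)$ with $\nu\in B$ lie in $J$. There
the functions \eqref{range} determine $\theta$, because $B$ generates $\ZZ^N$.
This gives (c).
\end{proof}

A category argument turns the approximation into an exact statement.

\begin{theorem}\label{generic}
There is a realization of $L^2(E)$ such that $W$ maps $L^2(E)$ onto
$L^2_0(\Om)$ and the functions in $W\,L^2(J\cup-J)$ generate the
$\sigma$-algebra of $\Om$. The laws of such realizations contain a dense
$G_\delta$-subset of $\cP$.
\end{theorem}
\begin{proof}
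Let $F$ be one of the countably many functions $\cos(\sum a_ix_i)$ and
$\sin(\sum a_ix_i)$ on $\RR^\NN$, with finite sums and rational $a_i$. These
functions are total in $L^2$ of every probability measure. We also regard $F$
as a function on a realization, by substituting $x_i=Wb_i$. For
$\varepsilon>0$, let $\cO(F,\varepsilon)$ be the set of laws for which
\[
  \|F-a-Wf\|_2<\varepsilon\quad\text{and}\quad
  \|F-\varPsi(Wf_1,\ldots,Wf_r)\|_2<\varepsilon
\]
hold for some $a\in\RR$, some real $f\in L^2(E)$, some real
$f_i\in L^2(J\cup-J)$ and some bounded continuous $\varPsi$. This set is open
by Lemma~\ref{polish}.

To show that it is dense, take any realization and any neighbourhood of its
law. Choose $k$ so large that $F$ depends only on the first $k$ coordinates,
and that the neighbourhood contains all laws whose marginal on these
coordinates is sufficiently close to the given one. Apply
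Proposition~\ref{approximation} with $Y=F(X)-\int F(X)\dd P$ and a small
$\varepsilon'$. As $X\circ\varPi$ has the distribution of $X$, part (a) puts
the new law into the neighbourhood. It also shows that $F(W'h)$ is within
$O(\varepsilon')$ of $F(X)\circ\varPi$ in $L^2$, since $F$ is Lipschitz. The
first inequality now follows from (b). The second follows from (c), the
boundedness of $F$, and the density of bounded continuous functions in $L^2$.

By Baire's theorem, the intersection of all $\cO(F,1/j)$, $j\in\NN$, is a dense
$G_\delta$-set. Take a law in it, and a realization whose $\sigma$-algebra is
generated by the $Wb_i$. Every $F$ then lies in the closed subspace
$\CC\oplus WL^2(E)$ and is measurable with respect to $WL^2(J\cup-J)$. Since
the functions $F$ are total, both assertions follow.
\end{proof}

\section{Dynamical systems and absolutely continuous diffraction}
\label{Dynamical}

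We return to $G=\ZZ^a\times\RR^b$ and derive the two main results. The first
one is the classification of the dynamical spectra.

\begin{theorem}\label{main}
Let $n:\Ghat\to\{0,1,\ldots,\infty\}$ be measurable and not almost everywhere
zero. The following are equivalent:
\begin{itemize}
\item[\rm(i)] Some dynamical system for $G$ has absolutely continuous spectrum
with multiplicity function $n$.
\item[\rm(ii)] We have $n(-\lambda)=n(\lambda)$ almost everywhere, and
$\{n>0\}$ has positive measure in every non-empty open subset of $\Ghat$.
\end{itemize}
\end{theorem}
\begin{proof}
Lemma~\ref{necessary} shows that (i) implies (ii). Conversely, take $E$ and
$\varSigma$ from Lemma~\ref{lift} with $D=\{n>0\}$, and put
$J:=\varSigma\cap(\RR^d\times\{1\})$. Theorem~\ref{generic} yields an action of
$H$ for which $L^2_0(\Om)$ is equivalent to $L^2(E)$. By \eqref{count}, its
restriction to $G$ has the spectrum in (i).
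\end{proof}

For the second result we recall the setting of \cite{LS}. Let $\MM$ be the
space of Radon measures on $G$, with the vague topology and the translation
action. For $\varphi\in C_c(G)$ put
$f_\varphi(\omega):=\int\varphi(-s)\dd\omega(s)$. An invariant probability
measure $m$ on $\MM$ is \emph{square integrable} if
$\omega\mapsto f_\varphi(|\omega|)$ is in $L^2(\MM,m)$ for all $\varphi$. It
then has a \emph{diffraction measure} $\gammahat$. By
\cite[Proposition~5.1]{LS}, this measure is characterized by the fact that the
spectral measure of each $f_\varphi$ is $|\widehat\varphi|^2\,\gammahat$. The
closed span of the $f_\varphi$ is denoted by $\cU$. It is the part of
$L^2(\MM,m)$ which diffraction detects. The representation in \cite{LS} is
$t\mapsto U^{-t}$. This makes no difference for the symmetric measures
considered here.

\begin{theorem}\label{maindiff}
Let $\sigma\neq0$ be a finite, positive, symmetric, absolutely continuous
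measure on $\Ghat$, and let $n:\Ghat\to\{0,1,\ldots,\infty\}$ be measurable.
The following are equivalent:
\begin{itemize}
\item[\rm(i)] There is a square integrable invariant probability measure $m$ on
$\MM$ with $\gammahat=\sigma$, such that $(\MM,m)$ has absolutely continuous
spectrum with multiplicity function $n$.
\item[\rm(ii)] The function $n$ is admissible and $\sigma(\{n=0\})=0$.
\end{itemize}
In particular, each such $\sigma$ with full support is the diffraction measure
of a mixing measure dynamical system with $L^2(\MM,m)=\CC\oplus\cU$.
\end{theorem}
\begin{proof}
Assume (i). Each $|\widehat\varphi|^2\sigma$ is a spectral measure without an
atom at $0$, and so is carried by $\{n>0\}$. Hence $\sigma(\{n=0\})=0$ and
$n\neq0$. By Lemma~\ref{necessary}, $n$ is admissible.

Assume (ii), and let $\varrho$ be the density of $\sigma$. Take $E$ and
$\varSigma$ from Lemma~\ref{lift} with $D=\{\varrho>0\}$. Put
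$J:=\varSigma\cap(\RR^d\times\{1\})$, and let $(\Om,P,T,W)$ be as in
Theorem~\ref{generic}. The element $h:=1_\varSigma\sqrt{\varrho\circ\pr}$ of
$L^2(E)$ is real. Since $\pr$ is a bijection from $\varSigma$ to $D$, its
spectral measure for $G$ is $\sigma$, and its cyclic subspace for $G$ is
$L^2(\varSigma)$. This subspace contains $L^2(J\cup-J)$. Hence the
$G$-translates of $X:=Wh$ generate the $\sigma$-algebra of $\Om$.

For almost every $x\in\Om$, the function $s\mapsto X(T^{-s}x)$ is locally
integrable on $G$. Let $\omega_x$ be the measure with this density. The map
$x\mapsto\omega_x$ is measurable and equivariant. Let $m$ be the image of $P$.
It is square integrable because $X\in L^2(\Om)$. The function $f_\varphi$ pulls
back to $\int_G\varphi(s)U^sX\dd s$, and this shows $\gammahat=\sigma$. These
pull-backs span a dense subspace of the cyclic subspace of $X$, so they
generate the $\sigma$-algebra of $\Om$. The pull-back from $L^2(\MM,m)$ to
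$L^2(\Om)$ is therefore unitary, and (i) follows.

For the last statement take $n=1_D$. Then $\varSigma=E$, so $\cU$ corresponds
to all of $L^2_0(\Om)$.
\end{proof}

\section{Spectral multiplicities and Delone sets}\label{Consequences}

We close with two applications. The first answers the three questions of the
introduction. It applies in particular to single transformations and to flows.
The set of spectral multiplicities of a system is the set of essential values
of the multiplicity function on $L^2_0$.

\begin{coro}
The following hold for every $G=\ZZ^a\times\RR^b$ with $a+b\geq1$.
\begin{itemize}
\item[\rm(a)] For each $k\in\NN$, there is a mixing system with Lebesgue
spectrum of multiplicity $k$.
\item[\rm(b)] For each $\varepsilon>0$, there is a mixing system whose spectrum
on $L^2_0$ is simple, absolutely continuous and carried by a set of Haar
measure less than $\varepsilon$.
\item[\rm(c)] Each non-empty subset of $\NN\cup\{\infty\}$ is the set of
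spectral multiplicities of a mixing system whose maximal spectral type on
$L^2_0$ is Haar measure.
\end{itemize}
\end{coro}
\begin{proof}
Apply Theorem~\ref{main}. In (a), take $n=k$. In (b), let $n$ be the indicator
function of a symmetric, open, dense set of small measure. In (c), partition
$\Ghat$ into symmetric sets of positive measure, one for each element of the
given set, and let $n$ take the corresponding values.
\end{proof}

The systems can also be made of point sets. A Delone set is a uniformly
discrete and relatively dense subset of $\RR^d$, which we identify with its
counting measure.

\begin{coro}
Let $G=\RR^d$ and let $n$ be admissible. Then there is a mixing invariant
probability measure on the Delone sets which has absolutely continuous spectrum
with multiplicity function $n$. Apart from the Bragg peak at the origin, its
diffraction is absolutely continuous and carried by $\{n>0\}$.
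\end{coro}
\begin{proof}
Take a system from Theorem~\ref{main}. By ergodicity, almost all points have
the same stabilizer, and by mixing it is trivial. An essentially free
probability preserving action has a cocompact cross section
\cite[Theorem~4.2]{KPV}. That is, there are a Borel set $\varXi$ and $r>0$ such
that $R(x):=\{t:T^{-t}x\in\varXi\}$ is $r$-separated and relatively dense for
almost all $x$. Let $v$ be a Borel injection of $\varXi$ into the segment
$[r/4,r/3]$ of the first coordinate axis, and put
\[
  \varLambda_x:=\bigcup_{t\in R(x)}\{t,\ t+v(T^{-t}x)\}.
\]
This is a Delone set which depends equivariantly on $x$. Its pairs of points at
distance at most $r/3$ are exactly the displayed ones, and any one of them
determines $x$. So $x\mapsto\varLambda_x$ is an isomorphism onto its image. The
last statement holds because each $|\widehat\varphi|^2\gammahat$ is a spectral
measure of the system.
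\end{proof}

\textbf{Remark.} In particular, there are mixing Delone systems whose entire
diffuse scattering falls on a set of wave vectors of arbitrarily small volume.
We have not treated spectra which combine an absolutely continuous part with
non-trivial eigenvalues. There, multiplication by eigenfunctions forces $n$ to
be invariant under the group of eigenvalues. We do not know whether this is the
only further restriction.

\end{document}
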